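\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{esint}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\calD{\mathcal{D}}
\newcommand\calE{\mathcal{E}}
\newcommand\calK{\mathcal{K}}
\newcommand\loc{\mathrm{loc}}
\newcommand\pc{\mathrm{pc}}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Planar neo-Hookean elasticity]{Compactness and Regularity in Planar Neo-Hookean Elasticity}
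\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equilibrium equations of the planar neo-Hookean material $W(F)=\frac12|F|^2+h(\det F)$, with $h$ an arbitrary smooth convex function, and of its incompressible version. We prove that every compact subset of the stress-strain graph is div-curl closed in the sense of Conti, M\"uller and Ortiz, and that approximate equilibria with values in it converge strongly. We also prove that every weak solution with values in such a set is smooth. In particular, if $h$ is finite on $\R$, all Lipschitz weak solutions are smooth. No smallness, minimality, stationarity or injectivity is assumed. Both conclusions are known to fail for general strongly polyconvex energies. The proof rests on an algebraic identity which shows that the system is elliptic in the large at the states of greatest compression.
\end{abstract}

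\maketitle

\section{Introduction}

In \cite{CMO20}, Conti, M\"uller and Ortiz carried their Data-Driven theory of linear elasticity \cite{CMO18} over to finite kinematics. A material is described there by a set $\calD_\loc$ of pairs $(F,P)$ of deformation gradients and first Piola-Kirchhoff stresses. Their existence theorem needs this set to be {\sl div-curl closed}: if fields with values in $\calD_\loc$ converge weakly, and $\curl F$ and $\Div P$ converge strongly in negative norms, then the limit must take values in $\calD_\loc$. This is a form of a question of Tartar \cite{Tartar79}, who asked which constitutive relations survive weak convergence in the presence of balance laws.

The sufficient conditions found in \cite{CMO20} are variants of quasimonotonicity \cite{Zhang88}. They force equilibria with affine boundary values to be unique on every domain, which is not the case in finite elasticity, see \cite{PS97} and Example~\ref{ex:twist}. Accordingly, the examples in \cite{CMO20} have a volumetric energy that is dominated by a convex term and does not blow up under compression. Polyconvexity, which gives existence of minimizers \cite{Ball77}, is no substitute. Sz\'ekelyhidi \cite{Sz04}, following M\"uller and \v Sver\'ak \cite{MS03}, constructed a smooth, strongly polyconvex energy on $\R^{2\times2}$ for which compactness fails and which has Lipschitz equilibria that are nowhere $C^1$. The partial regularity theory of minimizers \cite{Evans86} therefore has no general counterpart for equilibria.

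Few energies outside the monotone regime are known to escape these constructions. For the area of two-dimensional graphs, Hirsch, Mooney and Tione proved that Lipschitz weak solutions are smooth \cite{HMT23}, see also \cite{HMT26}. For the degenerate energies $h(\det F)$, Tione \cite{Tione22} and Guerra and Tione \cite{GT24} obtained rigidity and compactness of the Jacobian. These are the only positive results on weak solutions listed in the recent overview in \cite{GT26}, a paper that treats conformally invariant energies under the additional assumption of stationarity for inner variations. For neo-Hookean materials, Bauman, Owen and Phillips \cite{BOP91,BOP91b,BOP92} developed a theory of maximum principles and regularity, which starts from classical or $C^{1,\beta}$ solutions. The counterexamples of \cite{MS03,Sz04} lie in the gap between Lipschitz and $C^1$.

The purpose of this paper is to close that gap for the planar neo-Hookean material
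\begin{equation}\label{eq:W}
 W(F)=\tfrac12|F|^2+h(\det F),\qquad F\in\R^{2\times2},
\end{equation}
whose equilibrium equation is
\begin{equation}\label{eq:EL}
 \Div\big(Du+\pi\cof Du\big)+f=0,\qquad \pi=h'(\det Du).
\end{equation}
Here $h$ is any smooth convex function on an open interval, for example on $\R$, or on $(0,\infty)$ with blow-up at $0$. We also treat the incompressible material, for which $\det Du=1$ and the pressure $-\pi$ is an unknown. Up to a constant factor, the plane-strain problems for Mooney-Rivlin materials are of this form.

We prove two theorems. Theorem~\ref{thm:closed} states that {\sl every compact subset of the stress-strain graph is div-curl closed}, and that div-curl convergent sequences with values in it converge strongly. This gives coercive, frame-indifferent, orientation-preserving closed data sets for a standard material, over an arbitrarily large range of strains. Theorem~\ref{thm:reg} states that {\sl every weak solution of \eqref{eq:EL} with values in such a set is smooth} if $f$ is smooth, with interior estimates, and that entire solutions without body forces are affine. Thus a Lipschitz weak solution is smooth in each of the following cases: $h$ is finite on $\R$; $h$ is defined on $(0,\infty)$ and $\det Du$ is bounded away from $0$; the material is incompressible and the pressure is bounded. Example~\ref{ex:double} shows that the bound on the pressure cannot be dropped.

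After setting up the problem in Section~\ref{sec:form}, we derive in Section~\ref{sec:ell} the identity \eqref{eq:key} on which everything depends. It attaches to each orientation-preserving state a linear combination of the deformation, the stress potential and the coordinates. This combination is a quasiregular map as long as the body is nowhere more compressed than in the given state. The identity yields unique continuation and an $\eps$-regularity theorem at the states of greatest compression. In Section~\ref{sec:closed} we show that an oscillating sequence would contain, at some scale, a solution that is smooth near a point of greatest compression, and we exclude this by a minimum principle. Section~\ref{sec:reg} contains the Liouville theorem and the regularity theorem, and Section~\ref{sec:dd} the consequences for the Data-Driven problem.

Several tools are taken from earlier work. The use of null Lagrangians and difference quotients for elliptic inclusions is due to \v Sver\'ak \cite{Sverak93}. The minimum principle for smooth solutions is of the type found in \cite{BOP91,BOP92}. Where the Jacobian may vanish, we view the components of $u$ as solutions of one scalar equation, as in \cite{GT26}, and use arguments of Lewy \cite{Lewy36} and of Alessandrini and Nesi \cite{AN01}. The correction of approximate solutions to quasiregular maps follows Faraco and Sz\'ekelyhidi \cite{FS08}.

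Our results concern two dimensions and bounded data sets. They do not include the examples with quartic growth of \cite{CMO20}, and we do not address boundary regularity or a priori bounds on the gradient.

\section{General formulation}\label{sec:form}

We write $A\cdot B=\Tr A^TB$, $a^\perp=(-a_2,a_1)$ and $a\times b=a^\perp\cdot b$. On $\R^{2\times2}$ the map $\cof$ is a linear isometric involution, it is multiplicative, and
\[
 A(\cof A)^T=\det A\,\Id,\qquad \det(A+B)=\det A+A\cdot\cof B+\det B .
\]
The operators $\curl$ and $\Div$ act on rows, and $\curl\cof P$ agrees with $\Div P$ up to signs and the order of the components.

\begin{assumption}[Material data set]\label{ass}
The set $\Gamma\subseteq\R^2$ is one of the following.
\begin{itemize}
\item[(C)] $\Gamma=\{(J,h'(J)):J\in I\}$, where $I$ is an open interval and $h\in C^\infty(I)$ is convex.
\item[(I)] $\Gamma=\{1\}\times\R$.
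\end{itemize}
The local material data set $\calD_\loc$ is a nonempty compact subset of
\[
 \calD_\Gamma:=\{(F,F+\pi\cof F): F\in\R^{2\times2},\ (\det F,\pi)\in\Gamma\}.
\]
\end{assumption}

\begin{definition}[Div-curl convergence, \cite{CMO20}]
Let $p,q\in(1,\infty)$ with $1/p+1/q=1$. A sequence $(F_k,P_k)$ div-curl converges to $(F,P)$ in $\Omega$ if it converges weakly in $L^p\times L^q$, $\curl F_k\to\curl F$ in $W^{-1,p}$ and $\Div P_k\to\Div P$ in $W^{-1,q}$.
\end{definition}

We pass to variables in which both balance laws say that a field is a gradient. In case (C) we change $h$ outside a compact interval, without affecting $\calD_\loc$, so that $I=\R$ and $0\le h''\le\Lambda$, and we set $c:=-h'(0)$. In case (I) we choose $c$ such that $\pi+c\ge0$ on $\calD_\loc$. We define $H:=\cof P+cF$ and from now on write $\pi$ for $\pi+c$ and $h(J)$ for $h(J)+cJ$. The invertible linear map $(F,P)\mapsto(F,H)$ takes $\calD_\loc$ to a compact subset of
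\begin{equation}\label{eq:K}
 K:=\{X=(F,H)\in\R^{4\times2}: H=\cof F+\pi F,\ (\det F,\pi)\in\Gamma\}.
\end{equation}
This is a smooth, closed, four-dimensional submanifold. Locally, solutions of \eqref{eq:EL} with $f=0$ correspond to maps $w=(u,U)$ with values in $\R^4$ and $Dw\in K$.

The quantities $J:=\det F$, $\pi$ and
\[
 s:=J+\pi
\]
are smooth functions on $K$. We use $s$ to order the states; small $s$ means strong compression. For two states $X,X'\in K$ we write throughout
\[
 D:=F-F',\qquad e:=\pi-\pi' .
\]
Then $H-H'=\cof D+\pi'D+eF$, and monotonicity of $\Gamma$ gives
\begin{equation}\label{eq:mono}
 e\,(J-J')\ge0,\qquad e+(J-J')=s-s' .
\end{equation}
In case (I), $s\ge1$ on the data set. In case (C), $h'(0)=0$, so that $J$ and $s$ have the same sign, $|e|\le\Lambda|J-J'|$ and $\pi^2\le\Lambda\pi J$.

\begin{remark}[Reflection]\label{rem:refl}
In case (C), let $S=\operatorname{diag}(1,-1)$. Replacing $(u,U)$ by $(Su,-SU)$ and $h(J)$ by $h(-J)$ preserves the problem and changes the signs of $J$, $\pi$ and $s$. All constants below are chosen to work for both versions of $h$.
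\end{remark}

By a {\sl null Lagrangian} we mean a linear combination $Q$ of the $2\times2$ minors of a $4\times2$ matrix. It satisfies $\int Q(Dv)\,dx=0$ for compactly supported $v\in W^{1,2}$.

\begin{definition}[Polyconvex hull]
Let $\calK\subseteq K$ be compact. A probability measure $\nu$ on $\calK$ represents $Y\in\R^{4\times2}$ if it has barycenter $Y$ and $\langle\nu,Q\rangle=Q(Y)$ for all null Lagrangians $Q$. The set of all such $Y$ is denoted by $\calK^\pc$.
\end{definition}

In this situation $\langle\nu,Q(\cdot-X')\rangle=Q(Y-X')$ for every $X'$. The set $\calK^\pc$ is compact, and by weak continuity of minors the inclusion $Dw\in\calK^\pc$ is preserved under locally uniform limits.

\begin{definition}[Approximate solutions]
An approximate solution with values in a compact set $\calK\subseteq K$ is a sequence $(X_k,w_k)$, with $X_k:B_{R_k}\to\calK$ measurable, $w_k\in W^{1,2}(B_{R_k};\R^4)$ and $R_k\to\infty$, such that $X_k-Dw_k\to0$ in $L^2_\loc(\R^2)$.
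\end{definition}

After passing to a subsequence and adding constants, $w_k\to w$ in $L^2_\loc$ and $X_k$ generates a Young measure $(\nu_x)$. By weak continuity of minors, $\nu_x$ represents $Dw(x)$ for almost every $x$. We refer to \cite{Mueller99} for these standard facts. The properties (Q1)--(Q3) of quasiregular maps used below are listed in Appendix~\ref{app}.

\section{One-sided ellipticity}\label{sec:ell}

For $X'=(F',H')\in K$ with $J'>0$ we define
\[
 B:=J'(F'F'^T)^{-1},\qquad \tau:=\Tr B,\qquad \Pi_{X'}(F,H):=H+(B-\pi'\Id)F .
\]
The matrix $B$ is positive definite with $\det B=1$. The map $\Pi_{X'}$ is left multiplication by a $2\times4$ matrix. Hence it takes gradients to gradients, and $\det\Pi_{X'}$ is a null Lagrangian.

\begin{lemma}\label{lem:key}
For all $X,X'\in K$ with $J'>0$,
\begin{equation}\label{eq:key}
 \det\Pi_{X'}(X-X')=Je^2+e|D|^2+\tau e(J-J')+D\cdot BD+2\det D .
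\end{equation}
If $s\ge s'$ and $|X|\le L$, then
\begin{equation}\label{eq:qr}
 |\Pi_{X'}(X-X')|^2\le C\det\Pi_{X'}(X-X'),
\end{equation}
with $C$ depending only on $X'$ and $L$, and $\Pi_{X'}(X-X')=0$ only if $X=X'$.
\end{lemma}

\begin{proof}
We have $\Pi_{X'}(X-X')=eF+M$ with $M:=\cof D+BD$, so its determinant is $Je^2+eF\cdot\cof M+\det M$. Moreover, $\det M=D\cdot BD+2\det D$. Let $A:=\cof B=B^{-1}$. Then $A+B=\tau\Id$, $BF'=\cof F'$ and $\cof M=D+A\cof D$. We insert $F=F'+D$ and use $F'\cdot D=BF'\cdot\cof D$ and $AD\cdot\cof D=\tau\det D$, to obtain
\[
 F\cdot\cof M=|D|^2+(A+B)F'\cdot\cof D+\tau\det D=|D|^2+\tau(J-J').
\]
This proves \eqref{eq:key}.

Let $\tilde D:=B^{1/2}D$. Then $M=B^{1/2}(\tilde D+\cof\tilde D)$, and the last factor is conformal. Therefore $|M|^2=\tau\det M$. If $s\ge s'$, then $e\ge0$ and $J\ge J'$ by \eqref{eq:mono}. Hence \eqref{eq:key} is at least $J'e^2+|M|^2/\tau$, which gives \eqref{eq:qr}.

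If in addition $\Pi_{X'}(X-X')=0$, then $e=0$ and $M=0$, so $\tilde D$ is anticonformal. Since $B^{1/2}F'$ is conformal, $\cof F'\cdot D=B^{1/2}F'\cdot\tilde D=0$. Thus $0\le J-J'=\det D=-|\tilde D|^2/2$, and $X=X'$.
\end{proof}

For states with vanishing Jacobian we use instead, for $|\xi|=1$, the null Lagrangian
\[
 Q_\xi(F,H):=(F^T\xi)\times(H^T\xi^\perp).
\]
Since $(\cof F)^T\xi^\perp=(F^T\xi)^\perp$, it satisfies
\begin{equation}\label{eq:Qxi}
 Q_\xi(X)=|F^T\xi|^2+\pi J\qquad\text{for }X\in K .
\end{equation}

\begin{lemma}\label{lem:ell}
Let $L,m>0$. There are $\kappa_0\in(0,\frac12]$, depending only on $\Gamma$ and $L$, and $\kappa,C>0$, depending also on $m$, with the following property. Let $\calK\subseteq K$ be compact with $|X|\le L$ on $\calK$, and let $X_0\in\calK$. Assume one of the following:
\begin{itemize}
\item[(a)] we are in case {\rm(C)} and $|s(X_0)|\le2\kappa_0$;
\item[(b)] $s(X_0)\ge m$, and $s\ge s(X_0)-\kappa$ on $\calK$.
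\end{itemize}
Then:
\begin{itemize}
\item[(i)] Every $Y\in\calK^\pc$ with $|Y-X_0|\le\kappa$ lies in $\calK$ and is represented only by $\delta_Y$.
\item[(ii)] There is a null Lagrangian $Q$ with $|Q|\le C|\cdot|^2$ such that
\[
 Q(Y-Y')\ge|Y-Y'|^2\quad\text{for all }Y,Y'\in\calK^\pc\text{ with }|Y'-X_0|\le\kappa .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We first find $Q$ such that, for $\kappa$ small,
\begin{equation}\label{eq:pair}
 Q(X-X')\ge|X-X'|^2\quad\text{for }X\in\calK,\ X'\in K,\ |X'-X_0|\le2\kappa .
\end{equation}
We use that $|X-X'|\le C(|D|+|e|)$.

In case (b), let $Q_{X'}(F,H):=\det\Pi_{X'}(F,H)-2\det F$. For small $\kappa$, both $J$ and $J'$ are bounded below by a positive constant, and $e\ge-C\kappa$ by \eqref{eq:mono}. From \eqref{eq:key} and $B\ge\Id/\tau$ we obtain
\[
 Q_{X'}(X-X')\ge Je^2+(\tau^{-1}-C\kappa)|D|^2\ge c|X-X'|^2 .
\]
The coefficients of $Q_{X'}$ and $Q_{X_0}$ differ by $O(\kappa)$. Hence a multiple of $Q_{X_0}$ satisfies \eqref{eq:pair}.

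In case (a), we choose a unit vector $\xi$ with $|F_0^T\xi|^2\le|\det F_0|\le2\kappa_0$. After a rotation of the target, $\xi=(1,0)$. We denote the rows of a matrix by subscripts $1,2$. For $\kappa\le\kappa_0$ we have $|F'_1|+|\pi'|\le C\sqrt{\kappa_0}$. From $J-J'=D_1\times F_2+F_1'\times D_2$ and $|e|\le C|D|$ we get
\begin{align*}
 Q_\xi(X-X')&=D_1\times(D_1^\perp+\pi'D_2+eF_2)\\
 &=|D_1|^2+e(J-J')+\pi'\det D-e\,F_1'\times D_2\\
 &\ge e(J-J')-C\sqrt{\kappa_0}\,|D|^2 .
\end{align*}
The null Lagrangian $Q_*(F,H):=H\cdot\cof F$ satisfies
\begin{equation}\label{eq:Qstar}
 Q_*(X-X')=|D|^2+e(J-J')+(2\pi'+e)\det D .
\end{equation}
Since $D$ is bounded and $e^2\le\Lambda e(J-J')$, there is $N$, depending only on $L$ and $\Lambda$, such that $|e\det D|\le\frac14|D|^2+Ne(J-J')$. For $\kappa_0$ small we conclude that $(Q_*+NQ_\xi)(X-X')\ge\frac12|D|^2$. A multiple of this form satisfies \eqref{eq:pair}.

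Now let $\nu$ represent $Y$, with $|Y-X_0|\le\kappa$, and let $X'$ be a point of $K$ nearest to $Y$. By \eqref{eq:pair},
\[
 \langle\nu,|\cdot-X'|^2\rangle\le Q(Y-X')\le C|Y-X'|^2 .
\]
The vector $Y-X'$ is normal to $K$ at $X'$, and for $X\in\calK$ the normal component of $X-X'$ is at most $C|X-X'|^2$. Integrating with respect to $\nu$ gives $|Y-X'|\le C|Y-X'|^2$. After decreasing $\kappa$, this forces $Y=X'$ and $\nu=\delta_Y$, which is (i). Assertion (ii) follows from (i) by integrating \eqref{eq:pair} with respect to a measure representing $Y$.
\end{proof}

\begin{remark}\label{rem:smooth}
We may apply \eqref{eq:pair} with $\calK$ a small neighbourhood in $K$ of a given state, after a reflection if necessary. Since null Lagrangians vanish on matrices of rank one, the tangent spaces of $K$ contain no such matrices. Thus $Dw+R\in K$ is a determined elliptic system of first order for $w$. If $R$ is smooth, difference quotients and Schauder estimates show that its $C^{1,\alpha}$ solutions are smooth.
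\end{remark}

Given $X_0$, we measure the distance of $w$ from an affine map with gradient $X_0$ by the scale-invariant quantity
\[
 \Theta(w;x,r):=r^{-2}\min_{b\in\R^4}\|w(y)-X_0y-b\|_{L^2(B_r(x))}.
\]
For a field $X$ we denote by $(X)_{x,r}$ its mean on $B_r(x)$, and we set $E(x,r):=\fint_{B_r(x)}|X-(X)_{x,r}|^2dy$. The field $R$ in the next statement will account for body forces.

\begin{proposition}[$\eps$-regularity]\label{prop:eps}
In the setting of Lemma~\ref{lem:ell} there are $\alpha,\delta,C>0$, depending only on $\Gamma$, $L$ and $m$, such that the following holds. If $X=Dw+R\in\calK^\pc$ almost everywhere in $B_1$ and
\[
 \eps:=\Theta(w;0,1)+\|R\|_{C^{1/2}(B_1)}\le\delta ,
\]
then $\|X-X_0\|_{C^\alpha(B_{1/4})}\le C\eps\le\kappa$. In particular, $X\in\calK$ in $B_{1/4}$.
\end{proposition}

\begin{proof}
Let $Q$ be as in Lemma~\ref{lem:ell}(ii). If $Q(Dv)\ge\frac12|Dv|^2-G$ on a disc $B_{2r}$, with $G\ge0$, then the identity $\int Q(D(\zeta(v-b)))\,dx=0$ for a cut-off function $\zeta$ gives
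\begin{equation}\label{eq:cacc}
 \int_{B_r}|Dv|^2dx\le\frac C{r^2}\int_{B_{2r}\setminus B_r}|v-b|^2dx+C\int_{B_{2r}}G\,dx
\end{equation}
for all $b\in\R^4$. With $v=w-X_0x$ and $G=C|R|^2$ we obtain $\|X-X_0\|_{L^2(B_{1/2})}\le C\eps$.

Let $\rho:=[R]_{C^{1/2}}$. We claim that there are $\gamma>0$ and $t>2$ such that
\begin{equation}\label{eq:decay}
 E(x,\theta r)\le C\theta^\gamma E(x,r)+C\theta^{-2}\Big(r\rho^2+\big(E(x,r)+r\rho^2\big)^{t/2}\Big)
\end{equation}
whenever $B_r(x)\subseteq B_1$, $\theta\le\frac1{16}$, $|(X)_{x,r}-X_0|\le\kappa/4$ and $E(x,r)\le(\kappa/4)^2$.

After scaling and adding a linear map to $w$, we may assume $x=0$, $r=1$ and $R(0)=0$. Let $E:=E(0,1)$, and choose $Y\in\calK^\pc$ with $|Y-(X)_{0,1}|^2\le E$. Then $|Y-X_0|\le\kappa/2$, so $v=w-Yx$ satisfies \eqref{eq:cacc} on all discs, with $G=C\rho^2$. The Sobolev-Poincar\'e inequality and Gehring's lemma \cite[Ch.~V]{Giaquinta83} give $\|X-Y\|^2_{L^t(B_{1/2})}\le C(E+\rho^2)$ for some $t>2$. Therefore the set $T:=\{x\in B_{1/2}:|X(x)-X_0|>\kappa\}$ satisfies
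\[
 |T|\le C(E+\rho^2)^{t/2}.
\]
For $|z|\le2\theta$, let $v_z:=w(\cdot+z)-w$. By Lemma~\ref{lem:ell}(ii), $v_z$ satisfies \eqref{eq:cacc} in $B_{1/4}$ with $G=C(\chi_T+\rho^2)$. We apply Poincar\'e's inequality on the annulus, fill the hole and iterate. This gives $\gamma>0$ such that
\[
 \int_{B_\theta}|Dv_z|^2dx\le C\theta^\gamma\int_{B_{1/8}}|Dv_z|^2dx+C(|T|+\rho^2).
\]
By \eqref{eq:cacc} with $b=Yz$, the integral on the right is at most $C\theta^2E+C(|T|+\rho^2)$. Since
\[
 E(0,\theta)\le C\theta^{-4}\int_{B_{2\theta}}\int_{B_\theta}|X(x+z)-X(x)|^2dx\,dz ,
\]
the claim follows.

We fix $\theta$ with $C\theta^\gamma\le\frac14$. As long as $E(x,r)+r\rho^2$ is small and the mean is close to $X_0$, \eqref{eq:decay} yields $E(x,\theta r)\le\frac12E(x,r)+Cr\rho^2$. For $x\in B_{1/4}$ and $\delta$ small, induction gives $E(x,\theta^j/4)\le C(3/4)^j\eps^2$ and $|(X)_{x,\theta^j/4}-X_0|\le C\eps$ for all $j$. Campanato's criterion and Lemma~\ref{lem:ell}(i) conclude the proof.
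\end{proof}

\section{Div-curl closed material data sets}\label{sec:closed}

\begin{theorem}[Closedness and compactness]\label{thm:closed}
Let Assumption~\ref{ass} hold and let $\Omega\subseteq\R^2$ be open and bounded. Assume that $(F_k,P_k)\in\calD_\loc$ almost everywhere and that $(F_k,P_k)$ div-curl converges to $(F,P)$. Then $(F_k,P_k)\to(F,P)$ strongly in $L^r(\Omega)$ for every $r<\infty$. In particular, $(F,P)\in\calD_\loc$ almost everywhere, that is, $\calD_\loc$ is div-curl closed.
\end{theorem}

Before giving the proof we recall a classical example, which shows that the theorem cannot be obtained from quasimonotonicity.

\begin{example}\label{ex:twist}
In case {\rm(I)}, consider on an annulus, in polar coordinates,
\[
 u=re^{i(\theta+\psi(r))},\qquad \psi=c_1r^{-2}+c_2,\qquad \frac{d\pi}{dr}=r\Big(\frac{d\psi}{dr}\Big)^2 .
\]
This is a smooth solution with $f=0$. For suitable $c_1\ne0$ and $c_2$ it equals the identity on the boundary. Then $\int(P-P_0)\cdot(Du-\Id)\,dx=0$ for every constant stress $P_0$, although $u$ is not affine.
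\end{example}

\subsection{Rigidity at extremal states}

\begin{lemma}\label{lem:min}
Let $\calK\subseteq K$ be compact and let $X_0\in\calK$ satisfy $0<s(X_0)=\min_\calK s$. Assume that $Dw\in\calK^\pc$ almost everywhere in $\R^2$, that near some point $y$ the map $w$ is smooth with $Dw\in\calK$, and that $Dw(y)=X_0$. Then $Dw\equiv X_0$.
\end{lemma}

\begin{proof}
We first work in a small disc around $y$, where $J\ge c>0$ and $\Delta u=-\cof F\,\nabla\pi$. Since $\cof F$ is divergence-free,
\[
 \Delta J=\Div\big((\cof F)^T\Delta u\big)+2(\det\partial_1F+\det\partial_2F).
\]
In complex notation, let $a:=u_z$ and $b:=u_{\bar z}$. Then $J=|a|^2-|b|^2$ and $a_{\bar z}=b_z=\Delta u/4$, and the previous identity becomes
\begin{equation}\label{eq:bop}
 \Div\big(\nabla J+\cof(F^TF)\nabla\pi\big)=4\big(|a_z|^2-|b_{\bar z}|^2\big).
\end{equation}
We have $\nabla\pi=t\nabla s$ and $\nabla J=(1-t)\nabla s$, with $t=h''/(1+h'')$ in case (C) and $t=1$ in case (I). The left-hand side of \eqref{eq:bop} is therefore a smooth elliptic operator applied to $s$. From
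\[
 J_z=\bar a\,a_z-b\,\overline{b_{\bar z}}+a\,\overline{a_{\bar z}}-\bar b\,b_z
\]
and $|b|\le k|a|$, with $k<1$, we obtain
\begin{equation}\label{eq:az}
 |a_z|\le k|b_{\bar z}|+C|\nabla s| .
\end{equation}
Hence the right-hand side of \eqref{eq:bop} is at most $C|\nabla s|^2$. By Hopf's minimum principle, $s$ is constant in the disc. Then $\Delta u=0$, and \eqref{eq:bop} and \eqref{eq:az} give $a_z=b_{\bar z}=0$. Thus $Dw=X_0$ near $y$.

Let $g(x):=\Pi_{X_0}(w(x)-X_0x)$. Integrating \eqref{eq:qr} with respect to a measure $\nu_x$ that represents $Dw(x)$, we find
\[
 |Dg|^2\le\langle\nu_x,|\Pi_{X_0}(\cdot-X_0)|^2\rangle\le C\det Dg\quad\text{a.~e.\ in }\R^2 .
\]
So $g$ is quasiregular. It is constant near $y$, hence constant by (Q1). The last assertion of Lemma~\ref{lem:key} now gives $\nu_x=\delta_{X_0}$ almost everywhere.
\end{proof}

In the rest of this subsection we consider case (C). For $X\in K$ we have
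\begin{equation}\label{eq:sigma}
 H=\cof(F\sigma(F)),\qquad \sigma(F):=\Id+\frac{h'(J)}{J}\cof(F^TF).
\end{equation}
The matrix $\sigma(F)$ is symmetric, satisfies $\sigma(F)\ge\Id$, and is a smooth function of $F$ because $h'(0)=0$. To a map $w=(u,U)$ and a unit vector $\xi$ we associate the planar map
\[
 g_\xi:=(\xi\cdot u,\ \xi^\perp\cdot U),\qquad\text{so that}\quad\det Dg_\xi=Q_\xi(Dw).
\]

\begin{lemma}\label{lem:gxi}
Let $\calK\subseteq K$ be compact and $Dw\in\calK^\pc$ almost everywhere in $\R^2$.
\begin{itemize}
\item[(i)] The maps $g_\xi$ are quasiregular, with a constant depending only on $\calK$ and $\Lambda$.
\item[(ii)] If some $g_\xi$ is constant, then $Dw$ is a constant $Y\in\calK$ with $J(Y)=0$, and $Y$ is represented only by $\delta_Y$.
\item[(iii)] Assume that $w$ is smooth with $Dw\in K$ near $y$, that $Dg_\xi(y)=0$ and that $g_\xi$ is not constant. Then $g_\xi$ is not injective in any neighbourhood of $y$.
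\end{itemize}
\end{lemma}

\begin{proof}
On $\calK$, \eqref{eq:Qxi} and $\pi^2\le\Lambda\pi J$ give $|F^T\xi|^2+|H^T\xi^\perp|^2\le CQ_\xi(X)$. Integration with respect to a representing measure proves (i).

If $g_\xi$ is constant, the representing measures are supported in $\{F^T\xi=0\}$, where $J=\pi=0$ and $H=\cof F$. Hence $DU=\cof Du$, so $u$ is harmonic, and therefore affine by Liouville's theorem. The constant $Y=Dw$ lies in $K$ and has $J=\pi=0$. By \eqref{eq:Qstar}, a representing measure satisfies $\langle\nu,|F-Du|^2\rangle=\langle\nu,Q_*(\cdot-Y)\rangle=0$. This proves (ii).

For (iii), the function $\phi:=\xi\cdot u$ solves $\Div(\sigma(Du)\nabla\phi)=0$ near $y$, an equation with smooth coefficients. By (Q1) it is not constant near $y$, and $\nabla\phi(y)=0$. By the theorem of Hartman and Wintner \cite{HW53}, the level set of $\phi$ through $y$ consists near $y$ of at least four arcs that issue from $y$. The map $g_\xi$ takes this set into a line, so it cannot be injective on it.
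\end{proof}

\begin{lemma}\label{lem:sign}
Let $\sigma$ be a measurable symmetric matrix field on a disc, with $\Id\le\sigma\le C\Id$, and let $w=(u,U)\in W^{1,2}$ satisfy $DU=\cof(Du\,\sigma)$. Then the maps $g_\xi$ are quasiregular, with a constant depending only on $C$. If all of them are injective, then
\[
 Z(x,x'):=(u(x)-u(x'))\cdot(U(x)-U(x'))
\]
is either positive for all $x\ne x'$ or negative for all $x\ne x'$. Correspondingly, $\det Du\ge0$ or $\det Du\le0$ almost everywhere.
\end{lemma}

\begin{proof}
The rows of $Dg_\xi$ are $v:=Du^T\xi$ and $(\sigma v)^\perp$, so $\det Dg_\xi=v\cdot\sigma v\ge c|Dg_\xi|^2$. In particular, $w$ is continuous and differentiable almost everywhere. If $Z(x,x')=0$, there is a unit vector $\xi$ orthogonal to $u(x)-u(x')$ and parallel to $U(x)-U(x')$, and then $g_\xi(x)=g_\xi(x')$. Under the injectivity assumption $Z$ therefore has no zero on the connected set $\{x\ne x'\}$. The last assertion follows by letting $x'\to x$, since $Du^TDU=\det Du\,\cof\sigma$.
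\end{proof}

\subsection{Blow-up at an extremal state}

An oscillating sequence may approach an extremal state only on a small set, and on scales that we do not control. The next result selects a suitable scale by a covering argument. By a {\sl rescaling} of $w$ we mean a map $r^{-1}w(x+r\,\cdot)+b$.

\begin{proposition}\label{prop:blow}
Let $(X_k,w_k)$ be an approximate solution with values in $\calK$ and Young measure $(\nu_x)$. Let $X_0\in\calK$ satisfy $\int_{\R^2}\nu_x(B_\eta(X_0))\,dx>0$ for every $\eta>0$.
\begin{itemize}
\item[(i)] If $0<s(X_0)=\min_\calK s$, then $\nu_x=\delta_{X_0}$ almost everywhere.
\item[(ii)] If $J(X_0)=0$, then either $\nu_x=\delta_{X_0}$ almost everywhere, or the following holds. A sequence of rescalings of the $w_k$ converges in $L^2_\loc(\R^2)$ to a map $w^*$, and there are $\xi$ and $y$ such that the associated map $g^*_\xi$ is not constant, is smooth near $y$ with $Dg_\xi^*(y)=0$, and is not injective in any neighbourhood of $y$.
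\end{itemize}
\end{proposition}

\begin{proof}
In both cases Lemma~\ref{lem:ell} applies at $X_0$. Let $\delta$ be as in Proposition~\ref{prop:eps}, let $w$ be the limit of $w_k$, and assume that $\nu_x$ is not almost everywhere equal to $\delta_{X_0}$.

We fix a small $\eta>0$ and a closed disc $B_*$ with $2a:=\int_{B_*}\nu_x(B_\eta(X_0))\,dx>0$. There is $r_*>0$ such that $\Theta(w;x,r_*)>\delta$ for all $x\in B_*$. Indeed, otherwise Proposition~\ref{prop:eps} applies on arbitrarily large discs centered in $B_*$. Then $Dw$ is a constant within $\kappa$ of $X_0$, and $\nu_x=\delta_{Dw}$ by Lemma~\ref{lem:ell}(i). The hypothesis on $X_0$ gives $Dw=X_0$, which we have excluded. It follows that, for large $k$, also $\Theta(w_k;x,r_*)>\delta$ on $B_*$.

After decreasing $R_k$, we may assume that $\int_{B_{R_k}}|X_k-Dw_k|^2dx\le\eps_k^2$, with $0<\eps_k\to0$. Let $A_k$ be the set of $L^2$-Lebesgue points $x\in B_*$ of $X_k$ and $Dw_k$ at which $|X_k(x)-X_0|<\eta$ and the maximal function of $\chi_{B_{R_k}}|X_k-Dw_k|^2$ is at most $\eps_k$. By the weak type estimate for the maximal function, $|A_k|\ge a$ for large $k$. For $x\in A_k$, Poincar\'e's inequality gives
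\[
 \limsup_{r\to0}\Theta(w_k;x,r)\le C(\eta+\sqrt{\eps_k})<\delta .
\]
By continuity there is $r(x)\in(0,r_*)$ with $\Theta(w_k;x,r(x))=\delta$.

Vitali's lemma provides disjoint discs $B_{r(x)/40}(x)$, with $x\in A_k$, such that the discs $B_{r(x)/8}(x)$ cover $A_k$. The disjoint discs lie in a fixed bounded set. Hence one of them, with center $x_k$ and $r_k:=r(x_k)$, satisfies
\begin{equation}\label{eq:dens}
 |A_k\cap B_{r_k/8}(x_k)|\ge c_\eta r_k^2 ,
\end{equation}
with $c_\eta>0$ independent of $k$.

We set $\hat X_k:=X_k(x_k+r_k\,\cdot)$ and let $\hat w_k$ be the corresponding rescaling of $w_k$. By the bound on the maximal function at $x_k$, this is again an approximate solution. A subsequence of $\hat w_k$ converges to a map $w^\eta$ with $Dw^\eta\in\calK^\pc$ and $\Theta(w^\eta;0,1)=\delta$. By Proposition~\ref{prop:eps}, $\|Dw^\eta-X_0\|_{C^\alpha(B_{1/4})}\le\kappa$. By Lemma~\ref{lem:ell}(i), $\hat X_k\to Dw^\eta$ in measure on $B_{1/4}$. Then \eqref{eq:dens} yields a point $y_\eta\in\overline B_{1/8}$ with $|Dw^\eta(y_\eta)-X_0|\le\eta$.

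We now let $\eta\to0$. Along a subsequence, and up to constants, $w^\eta\to w^*$ locally uniformly in $\R^2$ and in $C^1(B_{1/4})$, and $y_\eta\to y$. By a diagonal argument, $w^*$ is a limit of rescalings of the $w_k$. We have $Dw^*\in\calK^\pc$. In $B_{1/4}$ the map $w^*$ is smooth with $Dw^*\in\calK$, by Remark~\ref{rem:smooth}. Moreover, $Dw^*(y)=X_0$, whereas $Dw^*\not\equiv X_0$ because $\Theta(w^*;0,1)=\delta$.

In case (i) this contradicts Lemma~\ref{lem:min}. In case (ii) we choose $\xi$ with $F_0^T\xi=0$. Then $Dg^*_\xi(y)=0$, and the remaining assertions follow from Lemma~\ref{lem:gxi}(ii) and (iii).
\end{proof}

\subsection{Proof of closedness}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $X_k=(F_k,H_k)$, with weak limit $X$. After passing to a subsequence, $X_k$ generates a Young measure $(\nu_x)$. It suffices to show that $\nu_x$ is a Dirac mass for almost every $x$.

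We first localize. For $\zeta\in C_c^\infty(\Omega)$, the fields $\zeta(X_k-X)$ are uniformly bounded, converge weakly to zero, and their curls converge to zero in $W^{-1,\min\{p,q\}}$. In the Helmholtz decomposition on a large torus, their solenoidal parts converge to zero in $L^{\min\{p,q\}}$ and are bounded in $L^r$ for all $r<\infty$. Thus, locally, there are $z_k\in W^{1,2}$ with $X_k-X-Dz_k\to0$ in $L^2$. Let $x_0$ be a Lebesgue point of $X$ and of $x\mapsto\langle\nu_x,\varphi\rangle$ for a countable dense set of continuous functions $\varphi$. A diagonal sequence, with $k\to\infty$ and then $r\to0$, of the pairs
\[
 \big(X_k(x_0+ry),\ r^{-1}z_k(x_0+ry)+X(x_0)y\big)
\]
is an approximate solution that generates the homogeneous Young measure $\nu:=\nu_{x_0}$. We denote it again by $(X_k,w_k)$. Its limit $w$ is affine. Replacing $X_k$ by a nearest point of $\calK:=\supp\nu$, we may assume that it takes values in $\calK$.

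If $s>0$ on $\calK$, we apply Proposition~\ref{prop:blow}(i) at a minimum point of $s$, and $\nu$ is a Dirac mass. This concludes the proof in case (I), and also for orientation-preserving data sets.

We turn to the general case (C). If one of the maps $g_\xi$ associated with $w$ is constant, then $\nu$ is a Dirac mass by Lemma~\ref{lem:gxi}(ii). We may thus assume that all these affine quasiregular maps are injective. Let $\sigma_k:=\sigma(F_k)$ and fix $j\in\mathbb N$. We solve
\[
 \Div(D\tilde u_k\,\sigma_k)=0\ \text{ in }B_{2j},\qquad \tilde u_k=u_k\ \text{ on }\partial B_{2j},
\]
and define $\tilde U_k$, with the same mean as $U_k$, by $D\tilde U_k=\cof(D\tilde u_k\,\sigma_k)$. By \eqref{eq:sigma}, $Du_k\,\sigma_k-\cof DU_k\to0$ in $L^2(B_{2j})$, and $\cof DU_k$ is divergence-free. The energy estimate gives $\tilde w_k-w_k\to0$ in $W^{1,2}(B_{2j})$. The maps $\tilde g_{k,\xi}$ are uniformly quasiregular by Lemma~\ref{lem:sign}. By (Q2) and compactness of the unit circle, for large $k$ all of them are injective in $B_j$.

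Taking a diagonal sequence, we may therefore assume that $w_k$ itself satisfies the hypotheses of Lemma~\ref{lem:sign} in $B_{R_k}$, with all $g_{k,\xi}$ injective. Along a subsequence, and after a reflection, $\det Du_k\ge0$. Hence $J\ge0$ on $\calK$. If $J>0$ on $\calK$ we are done. Otherwise we apply Proposition~\ref{prop:blow}(ii) at a point of $\calK$ with $J=0$. Its second alternative cannot occur, because $g^*_\xi$ would be a limit of injective, uniformly quasiregular maps, hence constant or injective by (Q2). So $\nu$ is a Dirac mass.
\end{proof}

\section{Regularity of solutions}\label{sec:reg}

\begin{theorem}[Regularity]\label{thm:reg}
Let Assumption~\ref{ass} hold. Let $\Omega\subseteq\R^2$ be open and $f\in L^\infty(\Omega;\R^2)$. Assume that $(Du,P)\in\calD_\loc$ almost everywhere and that $\Div P+f=0$ in the sense of distributions.
\begin{itemize}
\item[(i)] There is $\alpha>0$, depending only on $\Gamma$ and $\calD_\loc$, such that $Du$ and $P$ belong to $C^\alpha_\loc(\Omega)$. If $B_1\subseteq\Omega$, their norms in $C^\alpha(B_{1/2})$ are bounded in terms of $\Gamma$, $\calD_\loc$ and $\|f\|_{L^\infty}$.
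\item[(ii)] If $f$ is smooth, then $u$ and $P$ are smooth.
\item[(iii)] If $\Omega=\R^2$ and $f=0$, then $Du$ and $P$ are constant.
\end{itemize}
\end{theorem}

The following example, see \cite{BOP92}, shows that boundedness of the stress cannot be replaced by integrability.

\begin{example}\label{ex:double}
In case {\rm(I)}, let $u=re^{2i\theta}/\sqrt2$ and $\pi=\frac32\log r$. Then $\det Du=1$ and $\Div(Du+\pi\cof Du)=0$ in $B_1$. The map $u$ is Lipschitz and not $C^1$, and the stress lies in $L^t$ for all $t<\infty$.
\end{example}

\subsection{Entire solutions}

\begin{proof}[Proof of Theorem~\ref{thm:reg}(iii)]
Let $w:\R^2\to\R^4$ be Lipschitz with $Dw\in K$ and $w(0)=0$, and let $\calK$ be the essential range of $Dw$. The constant sequence $(Dw,w)$ is an approximate solution, and every $X_0\in\calK$ satisfies the hypothesis of Proposition~\ref{prop:blow}. If $s>0$ on $\calK$, then $w$ is affine by part (i) of that proposition. This settles case (I).

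In case (C), by (Q1) and (Q3), each nonconstant $g_\xi$ can be written as $p_\xi\circ\varphi_\xi$. Here $\varphi_\xi$ is a quasiconformal homeomorphism of the plane that fixes $0$, and $p_\xi$ is an entire function of polynomial growth, hence a polynomial.

{\sl Step 1.} We show that $w$ is affine under either of the following assumptions:
\begin{itemize}
\item[(A)] all $g_\xi$ are injective;
\item[(B)] there is $c>0$ such that $|g_\xi(x)|\ge c|x|$ for all $x$ and $\xi$.
\end{itemize}
Under (B), $p_\xi$ vanishes only at $0$ and is therefore a monomial. So in both cases $g_\xi$ is locally injective in $\R^2\setminus\{0\}$. By (Q2) and compactness of the unit circle, every $x\ne0$ is the center of a disc in which all $g_\xi$ are injective. By Lemma~\ref{lem:sign}, $Z$ has a strict sign on pairs of distinct points of such a disc. The signs agree for overlapping discs, and $\R^2\setminus\{0\}$ is connected. After a reflection, $J\ge0$ on $\calK$.

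If $J>0$ on $\calK$, we are done. Otherwise we apply Proposition~\ref{prop:blow}(ii), and we need to exclude its second alternative. Under (A) it is excluded by (Q2). Under (B), let $x_j$ and $r_j$ be the centers and scales of the rescalings, and let $y_j:=-x_j/r_j$. The rescaled maps are locally injective away from $y_j$. If $|y_j|\to\infty$, then $g_\xi^*$ is constant or locally injective by (Q2), a contradiction. Otherwise $y_j\to y_0$ along a subsequence, and $|g^*_\xi(z)-g_\xi^*(y_0)|\ge c|z-y_0|$ for all $z$. Since $Dg^*_\xi(y)=0$, this implies $y\ne y_0$. By (Q2), $g^*_\xi$ is injective near $y$, which is again a contradiction.

{\sl Step 2.} Suppose that $\max_{|x|\le R_j}|g_\xi(x)|=o(R_j)$ for some $\xi$ and some $R_j\to\infty$. A subsequence of $R_j^{-1}w(R_j\,\cdot)$ converges to a map $w^\infty$ for which $g^\infty_\xi$ vanishes in $B_1$, and hence in $\R^2$. By Lemma~\ref{lem:gxi}(ii), $Dw^\infty$ is a constant $X_0\in\calK$ with $J(X_0)=0$. Thus $\Theta(w;0,R_j)\to0$, and Proposition~\ref{prop:eps} shows that $w$ is affine.

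{\sl Step 3.} In the remaining case, $\max_{|x|=R}|g_\xi(x)|\ge c_\xi R$ for every $\xi$ and all large $R$, by the maximum principle. Since $p_\xi$ is a polynomial, (Q3) shows that the maximum and the minimum of $|g_\xi|$ on large circles are comparable. Hence $|g_\xi(x)|\ge c'_\xi|x|$ for $|x|\ge R_\xi$. As $|g_\xi(x)-g_{\xi'}(x)|\le C|\xi-\xi'||x|$, these constants can be chosen independently of $\xi$.

Let $w^\infty$ be a limit of $R_j^{-1}w(R_j\,\cdot)$ with $R_j\to\infty$. It satisfies (B), and $Dw^\infty\in\calK$ by Theorem~\ref{thm:closed}. By Step 1 it is affine. Therefore each $g_\xi$ has winding number one on large circles, so $p_\xi$ has degree one. Thus $w$ satisfies (A), and it is affine by Step 1.
\end{proof}

\subsection{Interior estimates}

\begin{proof}[Proof of Theorem~\ref{thm:reg}(i) and (ii)]
We may assume that $\Omega=B_1$. The gradient $R_0$ of a Newtonian potential solves $\Div R_0=-f$, with $\|R_0\|_{C^{1/2}}\le C\|f\|_{L^\infty}$, and it is smooth where $f$ is. Hence $X=(Du,H)$ can be written as $Dw+R$, with $R=(0,\cof R_0)$. By Remark~\ref{rem:smooth}, (ii) follows from (i).

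Let $L$ be a bound for $|X|$ on the data set. Let $\kappa_0$ be as in Lemma~\ref{lem:ell}, and let $\kappa$ and $\delta$ be the constants corresponding to $m=\kappa_0$. We fix $\eps>0$, small compared to $\kappa_0$, $\kappa$ and $\delta$. There is $r_0\in(0,\frac18)$, depending only on the data set and on $\|f\|_{L^\infty}$, such that
\begin{equation}\label{eq:vmo}
 E(x,r)+r\|R\|^2_{C^{1/2}}\le\eps^2\qquad\text{for all }x\in B_{3/4},\ r\le r_0 .
\end{equation}
Indeed, otherwise there are solutions and radii $r_j\to0$ that violate this bound. Their rescalings form an approximate solution. By Theorem~\ref{thm:closed} a subsequence converges strongly to an entire solution, whose gradient is constant by (iii). This is a contradiction.

We write $s$ for $s(X)$ and $s_{x,r}$ for its mean on $B_r(x)$. We call a disc as in \eqref{eq:vmo} {\sl good} if
\[
 |s_{x,r}|\le\tfrac32\kappa_0,\qquad\text{or}\qquad s\ge\max\{\kappa_0,\ s_{x,r}-\tfrac12\kappa\}\ \text{ a.~e.\ in }B_r(x).
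\]
The first alternative does not occur in case (I). On a good disc, let $\calK$ be the essential range of $X$, and choose $X_0\in\calK$ with $|X_0-(X)_{x,r}|\le\eps$. Then $|s(X_0)-s_{x,r}|\le C\eps$, so (a) or (b) of Lemma~\ref{lem:ell} holds. We add $R(x)y$ to $w$, rescale, and apply Poincar\'e's inequality and Proposition~\ref{prop:eps}. This gives
\begin{equation}\label{eq:good}
 r^\alpha[X]_{C^\alpha(B_{r/4}(x))}+\sup_{B_{r/4}(x)}|s-s_{x,r}|\le C\eps ,
\end{equation}
with $C$ independent of $\eps$. It remains to find, for each $x_0\in B_{1/2}$, a good disc $B_r(x)$ with $|x-x_0|\le r/8$ and with $r$ bounded below.

If $|s_{x_0,r_0}|\le\frac32\kappa_0$, then $B_{r_0}(x_0)$ is good. Otherwise, after a reflection, $s_{x_0,r_0}>\frac32\kappa_0$. We claim that $s\ge\kappa_0$ almost everywhere in $B_{r_0/2}(x_0)$. Let $x$ be a Lebesgue point in this disc with $s(x)<\kappa_0$. By \eqref{eq:vmo}, $s_{x,r_0/2}\ge\frac32\kappa_0-C\eps$. By continuity there is $r<r_0/2$ with $s_{x,r}=\frac54\kappa_0$. The disc $B_r(x)$ is good, and \eqref{eq:good} gives $s(x)\ge\frac54\kappa_0-C\eps$, a contradiction.

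Let $\mu(r)$ be the essential infimum of $s$ on $B_r(x_0)$. This function is monotone and bounded. Hence there is $r_1=16^{-j}r_0/2$, with $0\le j\le C/\kappa$, such that $\mu(r_1/16)\le\mu(r_1)+\kappa/4$. We choose a Lebesgue point $x\in B_{r_1/16}(x_0)$ with $s(x)\le\mu(r_1)+\kappa/3$. For $r\le r_1/2$, the disc $B_r(x)$ lies in $B_{r_1}(x_0)$, so it is good whenever $s_{x,r}\le\mu(r_1)+\kappa/2$. If $B_{r_1/2}(x)$ were not good, there would be $r<r_1/2$ with $s_{x,r}=\mu(r_1)+\kappa/2$. Then \eqref{eq:good} would give $s(x)\ge\mu(r_1)+\kappa/2-C\eps$, against the choice of $x$. Therefore $B_{r_1/2}(x)$ is good, which concludes the proof.
\end{proof}

\section{Existence of Data-Driven solutions}\label{sec:dd}

We return to the setting of \cite{CMO20}. Let $\Omega$ be a bounded Lipschitz domain. Let $\calE_0\subseteq L^p\times L^q$ be the set of pairs $(Du,P)$ that satisfy $\Div P+f=0$ and prescribed displacement and traction boundary conditions, as defined there. It is a closed affine subspace \cite[Sect.~3]{CMO20}.

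A compact data set is $(p,q)$-coercive for all exponents, and $PF^T$ is symmetric on $\calD_\Gamma$. For instance, if $I=(0,\infty)$, then for every $L$ the set
\[
 \{(F,DW(F)):|F|\le L,\ \det F\ge1/L\}
\]
is coercive, frame indifferent, orientation preserving and, by Theorem~\ref{thm:closed}, div-curl closed. The existence theorem of \cite{CMO20} thus applies to it. The following stronger statement also allows for finite and noisy samples of the material law.

\begin{theorem}
Let Assumption~\ref{ass} hold. Let $\calD_k\subseteq\R^{2\times2}\times\R^{2\times2}$ be nonempty sets with $\sup_{z\in\calD_k}\dist(z,\calD_\loc)\to0$, and let
\[
 \psi_k(F,P):=\inf\{|F-F'|^p+|P-P'|^q:(F',P')\in\calD_k\}.
\]
Assume that $(F_k,P_k)\in\calE_0$ and $\int_\Omega\psi_k(F_k,P_k)\,dx\to0$. Then a subsequence converges strongly in $L^p\times L^q$ to a pair $(Du,P)\in\calE_0$ with values in $\calD_\loc$. If $f$ is bounded, this pair is locally H\"older continuous in $\Omega$. If $f$ is also smooth, it is a smooth solution of the equilibrium equations.
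\end{theorem}

\begin{proof}
There are measurable fields $(F_k',P_k')$ with values in $\calD_\loc$ such that $(F_k-F_k',P_k-P_k')\to0$ in $L^p\times L^q$. A subsequence of $(F_k',P_k')$ converges weakly. It div-curl converges, since $\curl F_k=0$ and $\Div P_k=-f$. By Theorem~\ref{thm:closed} it converges strongly, and so does $(F_k,P_k)$. The limit lies in $\calE_0$ and takes values in $\calD_\loc$. Its regularity follows from Theorem~\ref{thm:reg}.
\end{proof}

As in \cite{CMO20}, whether the deviation can be made to vanish depends on the loads and on the boundary data.

\appendix
\section{Quasiregular maps}\label{app}

A map $g\in W^{1,2}_\loc(\Omega;\R^2)$ on a planar domain is quasiregular with constant $C$ if $|Dg|^2\le C\det Dg$ almost everywhere. Such a map is continuous and differentiable almost everywhere. We use the following standard facts, see \cite[Ch.~3 and~5]{AIM09}.

\begin{itemize}
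\item[(Q1)] Every quasiregular map is of the form $p\circ\varphi$, where $\varphi$ is a quasiconformal homeomorphism of the plane and $p$ is holomorphic on $\varphi(\Omega)$. In particular, a nonconstant quasiregular map is open and discrete.
\item[(Q2)] Let $g_k$ be quasiregular with a common constant, and let $g_k\to g$ in $L^2_\loc$. Then the convergence is locally uniform and $g$ is quasiregular. If all $g_k$ are injective, or all are locally injective, then $g$ has the same property or is constant. If $g$ is injective on a disc, then on each smaller concentric disc $g_k$ is injective for large $k$.
\item[(Q3)] A quasiconformal homeomorphism $\varphi$ of the plane with $\varphi(0)=0$ satisfies $\max_{|x|=R}|\varphi|\le C\min_{|x|=R}|\varphi|$ for all $R$. Moreover, $|\varphi(x)|\ge c|x|^\beta$ for large $|x|$, with some $c,\beta>0$.
\end{itemize}
The statements on injectivity in (Q2) follow from (Q1), the compactness of normalized quasiconformal maps, and Hurwitz's theorem.

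\end{document}
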